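# How fast can a load balancer forget? Two choices under unknown time-varying loads

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tasks with arbitrary arrival and service times are assigned on arrival to one of $n$ server pools, and each task is offered two random pools. The load is unknown and changes over time. Suppose that the number of tasks is at most $m$ throughout some interval, and that at most $\beta m$ tasks stay for the whole interval. We construct one policy that, for every $\beta<1/2$, leaves each pool with at most $m/n+O(1)$ tasks at the end of the interval. The excess has an exponential tail, uniformly in $n$, $m$ and the earlier history. The maximum is therefore $m/n+O(\log n)$, which is optimal for $\beta>0$. The constant $1/2$ is sharp: for $\beta>1/2$, no policy has an excess bounded independently of the load, even if it may use every pool. A second policy attains $m/n+O(\log\log n)$ once the tasks have been completely replaced three times.

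*Key words:* load balancing, time-varying loads, general service times, power of two choices.

## 1 Introduction

A streaming service runs many sessions in parallel on each of $n$ server pools. The duration of a session does not depend on where it runs, but its quality deteriorates when its pool is crowded. The dispatcher should therefore keep the pools equally loaded. It does not know the demand or the durations, and it cannot move a session that has started.

Goldsztajn, Borst and van Leeuwaarden [11] showed that a threshold policy can learn an unknown load. Once the load has stayed in a narrow range for long enough, the system is balanced at that level. Their results concern a fixed load per pool as $n\to\infty$. They assume exponential service times when the arrival rate varies, and Coxian service times when it is constant.

We study the underlying question without assumptions on the traffic: *after the load has changed, how much of the population must be replaced before balance at the new level can be guaranteed?* Some replacement is needed. If a random half of the tasks leaves a perfectly balanced system with $\rho$ tasks per pool, then the pools differ by about $\sqrt\rho$. We show that the answer is one half of the population, and that two random candidate pools per task are enough.

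### 1.1 Main contributions

Suppose that there are at most $m$ tasks throughout $[a,b]$, and that at most $\beta m$ tasks are present at both $a$ and $b$. The *overload* is the amount by which the fullest pool exceeds $m/n$ at time $b$. Its optimal worst-case order is as follows.

| Surviving fraction | Overload |
|---|---|
| $\beta>1/2$ | Unbounded, even if all pools are available to every task |
| $0<\beta<1/2$ | $\Theta(\log n)$, both with two choices and with all pools available |
| $\beta=0$ on three consecutive intervals | $\Theta(\log\log n)$ with two choices |

The first two rows are the main result. The policy behind the second row is not given $m$, $\beta$ or the interval. It tolerates a constant fraction of arbitrarily old tasks, so it does not have to wait for the longest service times to end. Join the Shortest Queue (JSQ) has no such guarantee, although it may use every pool.

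The policies have two layers. A reversible dispatching rule absorbs the randomness of the candidates, and its law is unaffected by the traffic. A small fraction of the tasks is steered across the edges of an expander by thresholds. In the main policy, the thresholds for load $m$ do not change while the load stays at or below $m$, and they dominate the thresholds for all smaller loads. This lets one policy serve every $m$ at once.

### 1.2 Related work

Infinite-server pools under power-of-$d$ dispatching were studied in [14] for exponential service times. Since sojourn times do not depend on the assignment, the model is also that of balls and bins with oblivious insertions and deletions.

Without deletions, choosing the less loaded of two pools gives overload $\log_2\log n+O(1)$ for every $m$ [1, 6]. With deletions and at most $m$ tasks at all times, the bounds of [9, 15] have an additional $O(m/n)$ term.

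The closest work is by Bansal and Kuszmaul [3]. They show that this greedy rule can have overload $\Omega(\sqrt m)$ on four pools, and they give a policy with overload $O(\log m)$. A variant has overload $O(\log M)$ relative to the largest load seen so far, where $M$ is a given upper bound on the load. These guarantees never forget a peak. Berenbrink, Friedetzky, Kling and Nagel [7] obtain an $O(\log n)$ bound relative to the current load when deletions are random and insertions have probability bounded away from zero. Constant overload is possible if tasks may be moved [5].

Several ingredients below have precedents:

- Keeping records of departed tasks, so that oblivious traffic preserves a fixed law, is the idea of the stone game in [3].
- Routing by ratios of a weight function is the principle of insensitive load balancing [8]. Our update is a step of the Gibbs sampler.
- Flows are used for balanced allocation in [2], and the logarithmic bound for electrical flows on expanders appears in [12].
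- We use the layered induction of [1], and a separate greedy treatment of overflowing tasks as in [4].
- The lower bounds start from the folklore example of random deletions recorded in [3].

### 1.3 Outline of the paper

Section 2 describes the model and the policies, and Section 3 states the results. Section 4 treats the dispatching rule. The three theorems are proved in Sections 5, 6 and 7. The appendix contains three estimates used in Section 7.

## 2 Model description

There are $n\ge2$ pools, and time counts events. The system is empty at all integer times $t\le0$. At each $t\ge1$, either a new task arrives or a specified task leaves. This *traffic sequence* is deterministic and arbitrary. Random traffic that is independent of the assignments is covered by conditioning. Let $N(t)$ be the number of tasks after event $t$, and let $X_i(t)$ be the number in pool $i$.

Each arriving task has two *candidates*, which are independent uniform pools, independent of the past. A *two-choice policy* assigns the task irrevocably to a candidate, using the past and its own randomness. An *unrestricted policy* may assign it to any pool.

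Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and $\mathbf 1_v$ is a unit coordinate vector.

### 2.1 Dispatching rule

Fix a loopless 4-regular multigraph $([n],E)$ whose Laplacian $\Lambda$ has second smallest eigenvalue at least $c$. Such graphs exist for all large $n$ by [10], and a doubled cycle serves for the remaining $n$. A *port* is a pair $h=(e,i)$ in which $i$ is an endpoint of $e$. The other port of $e$ is $h'$, and $\sum_{h\sim i}$ runs over the four ports at $i$.

The set of *labels* is $V=[n]\cup E$, with the probability distribution
$$q_i=\frac{10}{11n}\quad(i\in[n]),\qquad q_e=\frac1{22n}\quad(e\in E).$$

The dispatcher keeps a sequence of labels $\sigma=(\sigma_1,\sigma_2,\dots)$. The first $N(t)$ belong to the tasks present, oldest first, and the others form a stack of spare labels. It also keeps a *ledger* $\xi\in\mathbb Z^V$. Initially the labels are independent with law $q$, and the ledger is independent of them with law
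$$\nu(\xi)\propto F(\xi)\,e^{-\|\xi\|_1/8}\,\mathbf 1\{\xi_e\le0\text{ for all }e\in E\}.$$
The factor $F\in(0,1]$ is specified in Section 2.2. Events are handled as follows.

- **Departure at time $t$.** The label of the task moves to position $N(t)+1$, and the labels of younger tasks move down one position. The ledger is unchanged.
- **Arrival at time $t$.** First, a learning scheme names a *destination* pool for each edge. The destination of a label $i\in[n]$ is pool $i$. Put $s=N(t)$ and $\zeta=\xi-\mathbf 1_{\sigma_s}$. Draw $v\in V$ with probability proportional to $q_v\,\nu(\zeta+\mathbf 1_v)$. Set $\sigma_s=v$ and $\xi=\zeta+\mathbf 1_v$, and *select* the destination of $v$ for the task.

Lemma 4 shows that the draw can be made so that the selected pool is always a candidate. We write $Y_h$ for the number of tasks present that were sent through port $h$.

### 2.2 Learning schemes

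From the state at time $t$, define
$$K_t(l)=\sum_{s=1}^{l}\mathbf 1_{\sigma_s}-\xi\in\mathbb Z^V,\qquad l\ge0.$$
If $l\ge N(t)$, then at most $K_{t,v}(l)+\xi_v$ tasks have label $v$. In particular, at most $K_{t,e}(l)$ tasks have an edge label $e$. The learning schemes divide this amount between the two ports of $e$.

Let $\Lambda^+$ be the pseudoinverse of $\Lambda$. For $z\in\mathbb R^n$, $y\in\mathbb R^V$ and a port $h=(e,i)$ with $e=\{i,j\}$, put
$$(\Pi z)_h=(\Lambda^+z)_j-(\Lambda^+z)_i,\qquad y_i^\circ=y_i+\frac12\sum_{e\ni i}y_e,\qquad \Phi_h(y)=\frac{y_e}2+(\Pi y^\circ)_h.$$
Then $(\Pi z)_{h'}=-(\Pi z)_h$ and $\sum_{h\sim i}(\Pi z)_h=\bar z-z_i$, where $\bar z$ is the average of $z$. Hence
$$\Phi_h(y)+\Phi_{h'}(y)=y_e,\qquad y_i+\sum_{h\sim i}\Phi_h(y)=\frac1n\sum_{v\in V}y_v.\tag{1}$$
Thus $\Phi(K_t(l))$ is a perfectly balanced division. It is not monotone in $l$, and both schemes correct this.

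#### 2.2.1 Basic learning scheme

Take $F\equiv1$. Order the two ports of each edge $e$ as $h,h'$, and define the thresholds
$$Q_{t,h'}(m)=\inf_{l\ge m}\Big[K_{t,e}(l)-\inf_{k\ge l}\Phi_h(K_t(k))\Big],\qquad Q_{t,h}(m)=K_{t,e}(m)-Q_{t,h'}(m).\tag{2}$$
For an arrival at time $t$, each edge uses the port $h$ with the larger value of $Q_{t-1,h}(N(t))-Y_h$. Ties are broken in any fixed way. The task joins the selected pool.

#### 2.2.2 Refined learning scheme

This scheme is needed only for Theorem 3. Let $L=\log n$ and $\kappa=\log\log n$. Fix a large absolute constant $A$, then a large constant $B$, and assume that $n$ is large. Let $H_k(\xi)$ count the pools with $\xi_i\ge k$. Put $k_0=\lceil A\kappa\rceil$ and
$$F(\xi)=\prod_{k>k_0}\big(H_{k-1}(\xi)/n\big)^{H_k(\xi)/10},\qquad 0^0=1.$$

*Epochs.* Set $T_0=0$. Let $T_{g+1}$ be the first time after $T_g$ at which no task present at $T_g$ remains. Arrivals in $(T_g,T_{g+1}]$ belong to epoch $g$. Put $M_g(t)=\max_{T_g\le u\le t}N(u)$, $M_g=M_g(T_{g+1})$ and $M_{-1}=0$.

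*Thresholds.* With $K^g=K_{T_g}$, define
$$R^g_h(m)=\max_{0\le l\le m}\Big[\Phi_h(K^g(l))+\frac{m-l}{88n}\Big],\qquad D^g_h(m)=R^g_h(m)-\Phi_h(K^g(m)),$$
$$U^g_i(m)=\sup_{l\ge0}\Big[\sum_{h\sim i}D^g_h(l)-A\kappa-\frac{|l-m|}{nL^2}\Big]^+,\qquad Q^g(m)=R^g(m)+\Pi U^g(m).$$

*Guest seats.* At time $T_g$, compute
$$r_i=\Big\lfloor\Big(\sum_{h\sim i}\big[Q^{g-1}_h(M_{g-1})-Q^g_h(M_{g-1})\big]^+-A\kappa\Big)^+\Big\rfloor.\tag{3}$$
If $g=0$ or $4\sum_ir_i>n$, use $r=0$ instead. For the duration of the epoch, edge $\{i,j\}$ gets $r_i+r_j$ guest seats, each holding one task. All guest seats of the epoch are located at different pools.

For an arrival at time $t$, the destination of an edge is one of its vacant guest seats, if there is one. Otherwise the edge uses the port $h=(e,i)$ with the larger value of $Q^g_h(M_g(t))-r_i-Y_h$.

*Diversion.* For an arrival at time $t$ in epoch $g$, let $\bar M(t)=\max\{M_{g-1},M_g(t)\}$. The task is *diverted* if $\bar M(t)<nL^3$ and the selected pool holds more than $\bar M(t)/n+B\kappa$ undiverted tasks. It then joins the candidate with fewer diverted tasks. Labels, counters and seats are updated as if it had joined the selected pool. All other tasks join the selected pool.

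## 3 Main results

**Definition.** Let $m$ be a positive integer and $\beta\in[0,1)$. The traffic is *$(m,\beta)$-bounded* on $[a,b]$ if $N(t)\le m$ for all $t\in[a,b]$, and at most $\beta m$ tasks are present at both $a$ and $b$.

Nothing is assumed about the traffic before time $a$.

### 3.1 Basic learning scheme

**Theorem 1.** *The basic scheme is a two-choice policy. If the traffic is $(m,\beta)$-bounded on $[a,b]$ and $\beta<1/2$, then for every pool $i$ and every $x\ge0$,*
$$\mathbb P\big(X_i(b)\ge m/n+x\big)\le Ce^{-c(1-2\beta)x}.$$

By a union bound, the overload is $O(\log n/(1-2\beta))$, except with a probability that is any prescribed negative power of $n$.

The theorem applies at every time $b$. For example, look back until the youngest two thirds of the tasks present have been covered, and let $m$ be the peak over that window. The traffic is then $(m,1/3)$-bounded, regardless of the age of the remaining third.

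### 3.2 Lower bounds

**Theorem 2.** *In each case below there is a traffic sequence that is $(m,\beta)$-bounded on some $[a,b]$, has $N(b)=m$, and has the stated property.*

*(a) Let $\beta\in(1/2,1)$, let $\rho$ be an integer that is large in terms of $\beta$, and take any unrestricted policy. There are never more than $4\rho n$ tasks, and for some pool $i$,*
$$\mathbb E\big[(X_i(b)-m/n)^+\big]\ge c_\beta\sqrt\rho/\log\rho.$$

*(b) Let $\beta\in(0,1)$, let $n$ be large in terms of $\beta$, and take any unrestricted policy. The overload is at least $c_\beta\log n$ with probability at least $1/3$.*

*(c) Let $\beta\in(1/n,1)$ and $x>0$, and take JSQ. The overload is at least $x$ with probability at least $1/2$.*

*Here $c_\beta>0$ depends only on $\beta$.*

The bound in (a) is within a logarithmic factor of the imbalance of purely random assignment. The case $\beta=1/2$ remains open.

### 3.3 Refined learning scheme

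**Theorem 3.** *For all large $n$, the refined scheme is a two-choice policy with the following property. Let $a_0<a_1<a_2<b$, and suppose that the traffic is $(m,0)$-bounded on each of $[a_0,a_1]$, $[a_1,a_2]$ and $[a_2,b]$. Then*
$$\mathbb P\Big(\max_iX_i(b)>m/n+C\log\log n\Big)\le n^{-\log\log n}.$$

If service times are at most $\tau$ and tasks keep arriving, then a peak is forgotten after about $3\tau$ units of real time. The order $\log\log n$ is necessary for two-choice policies already when $n$ tasks arrive and none leaves [1].

**Remark.** The two candidates restrict where a task may run, as when its data are stored at two pools. They do not restrict what the dispatcher knows. Our policies keep global state and use an infinite sequence of private random labels. We do not claim the low implementation overhead of [11].

## 4 Properties of the dispatching rule

**Lemma 4.** *Under either scheme, the draw of the label can be coupled with the candidates so that the selected pool is a candidate.*

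*Proof.* Condition on the past, and put $w_v=\nu(\zeta+\mathbf 1_v)/\nu(\zeta)$. For an edge, $w_e\le e^{1/8}$.

Consider a pool with $\zeta_i=k$. Adding $\mathbf 1_i$ increases only $H_{k+1}$, and by one. This changes $F$ by at most two factors: $(H_k/n)^{1/10}$ and, when $H_{k+2}>0$, $(1+1/H_{k+1})^{H_{k+2}/10}$. The second lies in $[1,e^{1/10}]$, because $H_{k+2}\le H_{k+1}$. Under both schemes, therefore,
$$e^{-1/8}(H_k/n)^{1/10}\le w_i\le e^{1/8+1/10}.$$

The probability $p_i$ of selecting pool $i$ is proportional to
$$u_i=e^{1/8}\Big(w_i+\frac1{20}\sum_{e\text{ with destination }i}w_e\Big).$$
At most five edges have destination $i$, so $u_i\le e^{1/4}(e^{1/10}+1/4)<20/11$.

Let $S$ be a set of $sn$ pools. Its member with the $j$th largest ledger value has $H_{\zeta_i}\ge j$. Hence $\sum_{i\in S}u_i\ge\sum_{j\le sn}(j/n)^{1/10}\ge\frac{10}{11}ns^{11/10}$, and
$$p(S)\ge\frac{s^{11/10}}{s^{11/10}+2(1-s)}\ge s^2.$$
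The last inequality follows from $s^{11/10}(1+s)\ge2s^{8/5}\ge2s^2$.

The probability that both candidates lie in $S$ is $s^2$. By the max-flow min-cut theorem, there is thus a randomized choice between the candidates whose outcome has law $p$. Make this choice, and then draw the label from its conditional law given the selected pool. ∎

**Lemma 5.** *(a) At each time, $(\sigma,\xi)$ has law $q^{\otimes\mathbb N}\otimes\nu$.*

*(b) If $N\le m$ on $[a,b]$ and $l\ge m$, then $K_t(l)$ is constant over $t\in[a,b]$.*

*Proof.* A departure applies a deterministic permutation to the labels. An arrival resamples $\sigma_s$ from its conditional law under $q^{\otimes\mathbb N}\otimes\nu$, given the other labels and $\xi-\mathbf 1_{\sigma_s}$. Both operations preserve that law, which proves (a). In (b), all events involve positions at most $m$, and an arrival preserves $\mathbf 1_{\sigma_s}-\xi$. ∎

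We say that $Z$ has an *exponential tail* if $\mathbb P(Z>x)\le Ce^{-cx}$ for $x\ge0$. Write $f_h(v)=\Phi_h(\mathbf 1_v)$.

**Lemma 6.** *(a) The maps $\Pi$ and $\Phi$ have norm at most $C$ on $\ell^2$, and at most $C\log n$ on $\ell^1$ and on $\ell^\infty$.*

*(b) We have $\mathbb Ef_h(\sigma_1)=1/(44n)$. If $Z$ is $f_h(\sigma_1)$ or $f_h(\sigma_1)-\mathbf 1\{\sigma_1=e\}$, then*
$$\mathbb Ee^{\theta(Z-\mathbb EZ)}\le e^{C\theta^2/n}\qquad(|\theta|\le1).$$

*(c) Let $\eta\in\mathbb R^V$ have independent coordinates, with one law on $[n]$ and one on $E$. If each $|\eta_v|$ has an exponential tail, then so does $|\Phi_h(\eta)|$.*

*Proof.* Let $P=I-\Lambda/8$, and let $P_\infty$ be the averaging matrix. Then $\Lambda^+=\frac18\sum_{k\ge0}(P^k-P_\infty)$. The $k$th term has norm at most $(1-c)^k$ on $\ell^2$, and at most $\min\{2,\sqrt n(1-c)^k\}$ on $\ell^1$ and $\ell^\infty$. This gives (a), and in particular $\sum_vf_h(v)^2\le C$.

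If $y$ is constant on $[n]$ and constant on $E$, then $y^\circ$ is constant and $\Phi_h(y)=y_e/2$. Taking $y=q$ gives the mean in (b). The exponential bound follows from $|Z|\le C$ and $\mathbb EZ^2\le C/n$.

Taking $y=\mathbb E\eta$ gives $|\mathbb E\Phi_h(\eta)|\le C$. For small $|\theta|$, independence bounds the centered moment generating function of $\Phi_h(\eta)$ by $\exp(C\theta^2\sum_vf_h(v)^2)$. This proves (c). ∎

## 5 Basic learning scheme

For each port, let
$$I_{t,h}(m)=\Phi_h(K_t(m))-\inf_{l\ge m}\Phi_h(K_t(l)).$$
By Lemma 5(a), this is the maximum of a random walk with independent increments $-f_h(\sigma_s)$. Lemma 6(b) gives $\mathbb Ee^{-\theta f_h(\sigma_1)}\le1$ for a small absolute $\theta>0$. Doob's inequality then yields
$$\mathbb P(I_{t,h}(m)>x)\le e^{-\theta x}.\tag{4}$$

**Lemma 7.** *For every port, $Q_{t,h}(m)$ is nondecreasing in $m$, depends only on $(K_t(l))_{l\ge m}$, and satisfies*
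$$Q_{t,h}(m)\le\Phi_h(K_t(m))+I_{t,h'}(m).$$

*Proof.* Omit $t$, order the ports as in (2), and put $G(l)=\inf_{k\ge l}\Phi_h(K(k))$. The claim about dependence is immediate. The functions $G$, $K_e$ and $Q_{h'}$ are nondecreasing. Separating the term $l=m$ in (2) gives
$$Q_h(m)=\max\{G(m),\,K_e(m)-Q_{h'}(m+1)\}.$$
In particular $Q_h\ge G$. Both terms in the maximum are therefore at most $Q_h(m+1)$, so $Q_h$ is nondecreasing too.

Since $G(l)\le\Phi_h(K(l))$, (1) and (2) imply $Q_{h'}(m)\ge\inf_{l\ge m}\Phi_{h'}(K(l))$. Together with $Q_h\ge G$, this shows that both ports satisfy $Q(m)\ge\Phi(K(m))-I(m)$. The upper bounds follow because the two thresholds and the two values of $\Phi$ have the same sum $K_e(m)$. ∎

*Proof of Theorem 1.* Suppose that a task with label $e$ is sent through port $h$ at time $t$. By Lemmas 5(b) and 7, the thresholds used for it equal $Q_t(N(t))$. After its arrival, at most $K_{t,e}(N(t))$ tasks have label $e$. Before its arrival, the two counters of $e$ thus sum to less than the two thresholds. The counter of the chosen port is then below its threshold, so
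$$Y_h(t)\le Q_{t,h}(N(t))+1.$$
If $t\in(a,b]$, then Lemmas 5(b) and 7 also give
$$Q_{t,h}(N(t))\le Q_{t,h}(m)=Q_{b,h}(m).$$

From now on, all quantities refer to time $b$. Let $o\le\beta m$ be the number of tasks present at both $a$ and $b$. These occupy positions $1,\dots,o$. Let $O_e$ of them have label $e$.

If port $h$ was used during $(a,b]$, apply the preceding bounds to its last use. If it was not used, then $Y_h\le O_e$. In either case,
$$Y_h\le\max\{Q_h(m)+1,\,O_e\}\le\Phi_h(K(m))+1+I_{h'}(m)+\big[O_e-\Phi_h(K(m))\big]^+.$$
At most $K_i(m)+\xi_i$ tasks have label $i$. Adding the four ports at $i$ and using (1), we obtain
$$X_i\le\frac mn+4+\xi_i-\frac1n\sum_v\xi_v+\sum_{h=(e,i)}\Big(I_{h'}(m)+\big[O_e-\Phi_h(K(m))\big]^+\Big).\tag{5}$$

The ledger has independent coordinates with geometric tails. Thus $|\xi_i|$ has an exponential tail, and so does $n^{-1}\sum_v|\xi_v|$ by Jensen's inequality. The terms $I_{h'}(m)$ are covered by (4). For the remaining terms, write
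$$O_e-\Phi_h(K(m))=W+\Phi_h(\xi),\qquad W=\sum_{s=1}^m\big(\mathbf 1\{s\le o,\ \sigma_s=e\}-f_h(\sigma_s)\big).$$
Lemma 6(c) covers $\Phi_h(\xi)$. The summands of $W$ are independent, and
$$\mathbb EW\le\frac{\beta m}{22n}-\frac m{44n}=-\frac{(1-2\beta)m}{44n}.$$
By Lemma 6(b), $\mathbb Ee^{\theta W}\le\exp(\theta\,\mathbb EW+C\theta^2m/n)\le1$ for $\theta=c(1-2\beta)$ with $c$ small.

Each of the boundedly many error terms in (5) therefore exceeds $x$ with probability at most $Ce^{-c(1-2\beta)x}$. A union bound completes the proof. ∎

## 6 Lower bounds

We use random traffic that is independent of the policy. Averaging then provides a deterministic sequence.

*Proof of Theorem 2(a).* Let $2\rho n$ tasks arrive. Retain each independently with probability $1/2$, and let the others leave. Call the retained tasks group $0$, and let $s_0$ be their number. Put $\gamma=(1-\beta)/\beta<1$, $s_1=2\rho n$, and $s_{k+1}=\lceil\gamma s_k\rceil$ for $k\ge1$.

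Stage $k\ge0$ starts at a time $a_k$ when only group $k$ is present. Then $s_{k+1}$ new tasks arrive and form group $k+1$, the last one at time $b_k$. Then group $k$ leaves. With $m_k=s_k+s_{k+1}$, we have $s_k\le\beta m_k$. Hence the traffic is $(m_k,\beta)$-bounded on $[a_k,b_k]$, and $m_k\le4\rho n$. There is a $J=O_\beta(\log\rho)$ with $s_J\le n+1/(1-\gamma)$.

Let $Z_{k,i}$ be the number of tasks of group $k$ in pool $i$, minus $s_k/n$. The vector $Z_k+Z_{k+1}$ has coordinates $X_i(b_k)-m_k/n$, which sum to zero. By the triangle inequality,
$$\|Z_0\|_1\le\|Z_J\|_1+\sum_{k<J}\|Z_k+Z_{k+1}\|_1\le2s_J+2\sum_{k<J}\sum_i\big(X_i(b_k)-m_k/n\big)^+.\tag{6}$$

Condition on the assignment of the first $2\rho n$ tasks, and suppose that $y_i$ of them joined pool $i$. Then $Z_{0,i}$ equals $(y_i-2\rho)/2$ plus a weighted sum of independent symmetric signs. At least $y_i$ of the weights have absolute value at least $1/4$.

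If $y_i<\rho$, then $\mathbb E|Z_{0,i}|\ge\rho/2$ by Jensen's inequality. Otherwise, symmetry and Khintchine's inequality give $\mathbb E|Z_{0,i}|\ge c\sqrt\rho$. Thus $\mathbb E\|Z_0\|_1\ge cn\sqrt\rho$. For large $\rho$, one of the $Jn$ terms in the last sum of (6) has expectation at least $c\sqrt\rho/J$. ∎

*Proof of Theorem 2(b).* Put $p=\beta/8$. Let $k$ be the largest even integer with $p^k\ge n^{-1/2}$, and set $m=kn/2$. Let $2kn$ tasks arrive. However they are assigned, they contain $n$ disjoint sets of $k$ tasks, each lying within one pool.

Retain each task independently with probability $p$. One of these sets is retained entirely with probability at least $1-e^{-\sqrt n}$. By Markov's inequality, at most $\beta m$ tasks are retained with probability at least $1/2$. In that case, start the interval after the departures, and let tasks arrive until there are $m$. When both events occur, the overload is at least $k/2\ge c_\beta\log n$. ∎

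*Proof of Theorem 2(c).* Choose an integer $s$ such that $m=\lceil s/\beta\rceil$ satisfies $s-m/n\ge x$. Let $2\rho n$ tasks arrive, and retain each with probability $1/2$. Under JSQ, the remaining loads are independent $\mathrm{Bin}(2\rho,1/2)$ variables. For large $\rho$, they differ pairwise by more than $s$ with probability at least $1/2$.

On this event, the next $s$ arrivals all join the same pool. Let all other tasks leave, start the interval, and let tasks arrive until there are $m$. ∎

## 7 Refined learning scheme

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-4\kappa})$, uniformly in the traffic, the time and the load. The next two lemmas are proved in the appendix.

**Lemma 8.** *If $\xi$ has law $\nu$, then w.o.p.*
$$\max_{i\in[n]}\xi_i\le(A+C)\kappa,\qquad\sum_v\xi_v\ge-Cn,\qquad\|\xi\|_\infty\le L^{3/2},\qquad\sum_h\big(|\Phi_h(\xi)|-A\kappa\big)^+\le\frac n{L^{12}}.$$

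**Lemma 9.** *For each $g$ and $m$, the vector $U^g(m)$ is almost surely finite. Moreover, w.o.p., $\|U^g(m)\|_\infty\le4L^{3/2}$ and $\|U^g(m)\|_1\le n/L^{13}$.*

When $m$ increases by one, $R^g_h(m)$ increases by at least $1/(88n)$, while $U^g_i(m)$ changes by at most $1/(nL^2)$. By Lemma 6(a), $Q^g_h$ is therefore nondecreasing for large $n$. The definitions and (1) also give
$$Q^g_h(m)+Q^g_{h'}(m)\ge K^g_e(m),\tag{7}$$
$$K^g_i(m)+\sum_{h\sim i}Q^g_h(m)\le\frac mn+A\kappa+\frac1n\Big(\|U^g(m)\|_1-\sum_v\xi_v(T_g)\Big).\tag{8}$$

Let $\hat X_i(t)$ count the tasks present for which pool $i$ was selected, whether or not they were diverted.

**Proposition 10.** *Let $T_g\le t\le T_{g+1}$ and $m\ge\max\{M_{g-1},M_g(t)\}$. Then w.o.p. the bound $\hat X_i(t)\le m/n+B\kappa$ holds for all but $n/L^{11}$ pools. If $m\ge nL^3$, then w.o.p. it holds for every pool.*

*Proof.* Epoch $0$ contains one arrival, so assume $g\ge1$. The epochs and their peaks are deterministic. Work on the event where Lemma 8 holds at times $T_{g-1}$, $T_g$ and $t$, and Lemma 9 holds for epochs $g-1$ and $g$ at the levels $M_{g-1}$ and $m$. By Lemma 5(b),
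$$K^{g-1}(l)=K^g(l)\ \text{ for }l\ge M_{g-1},\qquad K_t(m)=K^g(m).\tag{9}$$

*Guest seats.* By (9), the terms $\Phi_h(K)$ cancel in (3). Since $D^g\ge0$,
$$r_i\le U_i^{g-1}+\sum_{h\sim i}\big(|(\Pi U^{g-1})_h|+|(\Pi U^g)_h|\big),$$
with all terms evaluated at $M_{g-1}$. Hence $\|r\|_1\le Cn/L^{12}$ and $\|r\|_\infty\le CL^{5/2}$. In particular, $r$ is not replaced by zero.

*Ports.* A task is sent through a port of $e=\{i,j\}$ only when all $r_i+r_j$ guest seats of $e$ are occupied. As in Section 5, (7) then implies that the counter of the chosen port $(e,i)$ is below its threshold minus $r_i$.

Every task present at $t$ belongs to epoch $g-1$ or $g$. Put $u_h=Q_h^{g-1}(M_{g-1})$ and $v_h=Q^g_h(m)$. Considering the youngest task counted by $Y_h(t)$, and using monotonicity, we get
$$Y_h(t)\le1+\max\{0,u_h,v_h-r_i\}\le1+\max\{u_h,v_h-r_i\}+Z_h,$$
where $Z_h=(r_i-v_h)^+$.

Either $u_h$ attains the last maximum at all four ports of $i$, or $v_h-r_i$ attains it at least once. Hence
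$$\sum_{h\sim i}\max\{u_h,v_h-r_i\}\le\max\Big\{\sum_{h\sim i}u_h,\ \sum_{h\sim i}v_h+\sum_{h\sim i}(u_h-v_h)^+-r_i\Big\}.$$
Monotonicity and (3) give $u_h\le Q_h^{g-1}(m)$ and $\sum_{h\sim i}(u_h-v_h)^+-r_i\le A\kappa+1$.

Pool $i$ also has at most two guests and at most $K_{t,i}(m)+\xi_i(t)$ tasks with label $i$. Applying (8) to both epochs and using (9), we obtain
$$\hat X_i(t)\le m/n+(3A+C)\kappa+\sum_{h\sim i}Z_h.$$

*The remaining error.* Taking $l=0$ in the definition of $R^g_h$ shows that
$$Z_h\le\Big(r_i+|\Phi_h(\xi(T_g))|+|(\Pi U^g(m))_h|-\frac m{88n}\Big)^+.$$
The three positive terms are at most $CL^{5/2}$, so $Z=0$ when $m\ge nL^3$. For any $m$, we have $\sum_h(Z_h-A\kappa)^+\le Cn/L^{12}$. Thus $\sum_{h\sim i}Z_h\le4A\kappa+1$ for all but $n/L^{11}$ pools. Taking $B\ge7A+C$ proves both claims. ∎

The first claim of the proposition makes diversions rare. The appendix derives the following consequence.

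**Lemma 11.** *At any given time, no pool holds more than $C\kappa$ diverted tasks, except with probability $O(n^{-2\kappa})$.*

*Proof of Theorem 3.* Let $T_g\le b<T_{g+1}$. We claim that the peaks of epochs $g-2$, $g-1$ and $g$, up to time $b$, are at most $m$. This is clear if $a_0\le0$.

Otherwise, consider the epoch that is running just after $a_0$. A task present at its start and at $a_1$ would also be present at $a_0$, which is impossible. So a new epoch starts in $(a_0,a_1]$. The same holds for the other two intervals, whence $T_{g-2}>a_0$. This proves the claim.

If $m\ge nL^3$, Proposition 10 bounds the number of undiverted tasks in every pool by $m/n+B\kappa$, w.o.p. If $m<nL^3$, every task present at $b$ arrived at a time $t$ with $\bar M(t)\le m<nL^3$. The diversion rule then bounds that number by $m/n+B\kappa+1$ surely. Adding the diverted tasks by Lemma 11 completes the proof. ∎

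## Appendix A: Auxiliary results

We use McDiarmid's inequality [13]: if a function of $k$ independent variables changes by at most $d$ when one variable changes, then it exceeds its mean by $x$ with probability at most $\exp(-2x^2/(kd^2))$.

*Proof of Lemma 8.* Let $\mathcal J$ be the set of pools with $\xi_i\ge k_0$. Under the product law obtained by taking $F\equiv1$, a pool belongs to $\mathcal J$ with probability $p\le L^{-A/8}$. Since $F\le1$, with equality when $\mathcal J$ is empty,
$$\nu(\mathcal J=S)\le\frac{\nu(\mathcal J=S)}{\nu(\mathcal J=\emptyset)}\le(2p)^{|S|}.$$
Summing over large sets $S$ shows that $H_{k_0}\le u_0:=n/L^{16}$ w.o.p., provided that $A$ is large.

For $k\ge k_0$, put $S_k=\sum_i(\xi_i-k)^+$. Condition on the ledger truncated at level $k$, and suppose that $H_k\le u\le n$. A vector $z$ of excesses above $k$ has weight at most $(e^{-1/8}(u/n)^{1/10})^{\|z\|_1}$ relative to $z=0$. This also bounds its conditional probability. Summing $H_k$ geometric series gives
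$$\mathbb P(H_k\le u,\ S_k\ge x)\le\theta^{-x}\exp\big(C\theta u(u/n)^{1/10}\big)\tag{10}$$
whenever $1\le\theta\le e^{1/16}(n/u)^{1/10}$.

Let $u_{j+1}=\max\{n(u_j/n)^{21/20},L^2\}$. Since $H_{k+1}\le S_k$, (10) with $\theta=e^{1/16}$ yields
$$\mathbb P(H_{k_0+j}\le u_j,\ H_{k_0+j+1}>u_{j+1})\le e^{-cL^2}.$$
After at most $C\kappa$ steps, $u_j=L^2$. Apply (10) once more, with $u=L^2$, $\theta=(n/u)^{1/10}/u\ge n^{1/20}$ and $x=80\kappa$. This proves the first assertion.

The factor $F$ depends only on $\mathcal J$ and the values there. Given these, the other coordinates are independent, and the pool coordinates have the two-sided geometric law conditioned to be below $k_0$. Replace the coordinates in $\mathcal J$ by independent samples from that law, and call the result $\eta$.

Then $\eta\le\xi$, and $\eta$ satisfies the assumptions of Lemma 6(c). Chernoff and union bounds give $\sum_v\eta_v\ge-Cn$ and $\|\eta\|_\infty\le L^{3/2}$ w.o.p. The second and third assertions follow.

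Finally, w.o.p., $\|\Phi(\xi-\eta)\|_1\le CL^{5/2}|\mathcal J|\le n/L^{13}$. By Lemma 6(c), the sum $\sum_h(|\Phi_h(\eta)|-A\kappa)^+$ has mean at most $n/L^{14}$ for large $A$. Conditioning on $\|\eta\|_\infty\le L^{3/2}$ preserves independence and at most doubles this mean. McDiarmid's inequality with $k=3n$ and $d=CL^{5/2}$ bounds the sum by $n/L^{13}$ w.o.p. This gives the last assertion. ∎

*Proof of Lemma 9.* Omit $g$. We have
$$D_h(l)=\max_{0\le j\le l}\ \sum_{j<s\le l}\Big(\frac1{88n}-f_h(\sigma_s)\Big).$$
The summands are independent with mean $-1/(88n)$. By Lemma 6(b), their moment generating function at a small absolute $\theta>0$ is at most $e^{-c/n}$. Thus $\mathbb P(D_h(l)>x)\le e^{-\theta x}$, which makes $U$ finite by the Borel–Cantelli lemma. Also, for fixed $h$ and $l$, the probability that some sum with $l-j>nL^2$ is positive is at most $e^{-cL^2}$.

By a union bound, the following hold w.o.p. at all pools and ports:

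- The terms with $|l-m|>nL^4$ in the definition of $U(m)$ vanish.
- For $|l-m|\le nL^4$, we have $D_h(l)\le L^{3/2}$, and the maximum defining $D_h(l)$ may be restricted to $l-j\le nL^2$.

This proves the bound on $\|U(m)\|_\infty$. It also shows that w.o.p. $U(m)$ equals the vector $\tilde U$ defined with these restrictions on $l$ and $j$.

Divide the range of $l$ into $O(L^4)$ blocks of length $n$. Within a block, $D_h$ is at most its initial value plus twice the largest absolute centered partial sum over the block. This bound has an exponential tail, by Lemma 6(b) and Doob's inequality. For large $A$, therefore,
$$\mathbb E\|\tilde U\|_1\le CnL^4e^{-cA\kappa}\le n/L^{14}.$$

The vector $\tilde U$ depends on at most $3nL^4$ labels. Changing one of them from $v$ to $w$ changes $\|\tilde U\|_1$ by at most $\sum_h|f_h(v)-f_h(w)|\le CL$. McDiarmid's inequality completes the proof. ∎

*Proof of Lemma 11.* Let $W_k(t)$ count the diverted tasks present at $t$ that found at least $k$ diverted tasks in the pool they joined. The $j$th oldest diverted task in a pool found at least $j-1$. Hence at most $W_k(t)$ pools have more than $k$ diverted tasks, and no pool has more than $k+W_k(t)$.

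Call a task *eligible* if $\bar M<nL^3$ at its arrival. The eligible tasks present at $t$ form a deterministic set. Its size is at most $nL^3$, because all of them were present when the youngest arrived.

Suppose that the first conclusion of Proposition 10 holds, with $m=\bar M$, just before an eligible task arrives. The task is diverted only if one of its candidates is exceptional, which has conditional probability at most $2/L^{11}$.

Put $u_0=n/L^7$ and
$$u_{k+1}=\max\{6nL^3(u_k/n)^2,\,L^2\},\qquad\pi_k=\sup_t\mathbb P(W_k(t)>u_k).$$
A union bound over the arrivals of the eligible tasks present, followed by comparison with a binomial variable, gives $\pi_0=O(nL^3\cdot n^{-4\kappa})$.

A task counts toward $W_{k+1}$ only if both of its candidates had more than $k$ diverted tasks. If $W_k\le u_k$ just before its arrival, this has conditional probability at most $(u_k/n)^2$. The same argument and a Chernoff bound give
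$$\pi_{k+1}\le nL^3\pi_k+2^{-L^2}.$$
The quantity $6L^3u_k/n$ starts below $1/e$ and is squared at each step until $u_k=L^2$. Hence $u_J=L^2$ for $J=\lceil\log_2L\rceil$. One more step, with binomial mean at most $L^7/n$, gives
$$\mathbb P(W_{J+1}(t)\ge4\kappa)\le nL^3\pi_J+(L^7/n)^{4\kappa}\le C(2nL^3)^{J+2}n^{-4\kappa}+n^{-2\kappa}.$$
Since $J+2\le3\kappa/2$ for large $n$, the right-hand side is $O(n^{-2\kappa})$. ∎
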